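\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ly}{\langle y\rangle}

\title[Compactness for $Q$-Curvature without a Maximum Principle]{The Critical Dimension for Compactness of Constant $Q$-Curvature Metrics without a Maximum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq5$ whose Weyl tensor vanishes nowhere. We prove that, if $n\geq11$, the conformal metrics of constant $Q$-curvature satisfy a priori bounds, with no hypothesis on the Yamabe invariant, the Paneitz operator or its Green's function. Consequently a generic conformal class contains only finitely many of them, up to scaling. In every dimension $5\leq n\leq10$ the bounds fail: we construct a conformal class on the torus, with nowhere vanishing Weyl tensor, that contains metrics with the same constant $Q$-curvature and unbounded volume. The positive results hold for the GJMS operator of any order $2k\geq4$ when $n\geq2k+7$. They follow from an interior estimate whose dimension range and exponent are both optimal.
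\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold with $n\geq5$. Its $Q$-curvature and Paneitz operator have the form
\begin{equation}\label{QP}
\begin{aligned}
Q_g&=-\frac{1}{2(n-1)}\Delta_gR_g+\alpha_1R_g^2-\frac{2}{(n-2)^2}|\Ric_g|^2,\\
P_gu&=\Delta_g^2u+\operatorname{div}_g\big((\alpha_2\Ric_g-\alpha_3R_g\,g)\nabla u\big)+\frac{n-4}{2}Q_gu,
\end{aligned}
\end{equation}
with dimensional constants $\alpha_j$. More generally, fix an integer $k\geq2$ with $n>2k$, and put
\[
a=\frac{n-2k}{2},\qquad p=\frac{n+2k}{n-2k}.
\]
The GJMS operator of order $2k$ \cite{GJMS}, also denoted by $P_g$, is a natural, formally self-adjoint operator with leading part $(-\Delta_g)^k$. It satisfies $P_{u^{2/a}g}(\varphi)=u^{-p}P_g(u\varphi)$, and its $Q$-curvature is $a^{-1}P_g1$. The case $k=2$ is \eqref{QP}. The metric $u^{2/a}g$ has constant $Q$-curvature exactly when the positive function $u$ solves
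\begin{equation}\label{main}
P_gu=\kappa u^p
\end{equation}
for some $\kappa\in\R$.

The basic difficulty in \eqref{main} is that $P_g$ has no maximum principle in general. For $k=2$, Gursky and Malchiodi \cite{GM} and Hang and Yang \cite{HY} found curvature conditions that restore it, and solved \eqref{main} under these conditions. For higher orders the situation is more delicate; see \cite{GLW}. In this paper we study the set of all solutions when no such condition is imposed.

\subsection{Compactness for $Q$-curvature and the main results}

For $k=2$ and $\kappa>0$, compactness theorems were proved by Hebey and Robert \cite{HR}, Qing and Raske \cite{QR}, G. Li \cite{GL}, Li and Xiong \cite{LX}, and Gong, Kim and Wei \cite{GKW1}, who reached all $n\leq24$. For arbitrary $k$ they are due to Mazumdar and Premoselli \cite{MP} and to Gong, Kim and Wei \cite{GKW3}, who found the sharp dimension at each order. The hypotheses of all these theorems include or imply a maximum principle, usually in the form of a positive Green's function. Under that assumption, a nowhere vanishing Weyl tensor gives compactness for $n\geq2k+4$ \cite{LX,MP}. For $k=2$ and $\kappa<0$, Li and Xiong obtain bounds without it.

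In high dimensions compactness can fail \cite{WZ,GKW1,GKW2}. Write $\mathfrak M_g$ for the set of metrics conformal to $g$ with fourth order $Q$-curvature $n(n^2-4)/8$. Caju and Silva Santos \cite{CS} showed that, for $n\geq25$, every metric with positive Yamabe invariant and positive Paneitz operator is $C^1$-close to a metric $g$ for which $\mathfrak M_g$ has unbounded volume. They observe that $C^2$-closeness is impossible, because of the theorem of Li and Xiong on nowhere vanishing Weyl tensor. That theorem rests on the maximum principle, and this leaves a question: does a nowhere vanishing Weyl tensor control the solutions by itself? Since the condition is generic, this is the question of what the set of solutions looks like in a typical conformal class.

For a closed manifold, always assumed connected, define
\[
\mathcal S_g=\Big\{(u,\kappa)\in C^{2k}(M)\times\R:\ u\geq0,\ P_gu=\kappa u^p,\ \int_Mu^{p+1}dv_g=1\Big\}.
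\]
The unit volume metrics of constant $Q$-curvature in $[g]$ correspond to the elements with $u>0$. We allow zeros because, without a maximum principle, a limit of positive solutions may vanish somewhere. Our main result answers the question in every dimension.

\begin{theoremletter}\label{thmA}
Let $k=2$.
\begin{enumerate}
\item[(a)] If $n\geq11$ and $(M^n,g)$ is closed with nowhere vanishing Weyl tensor, then $\mathcal S_g$ is compact, and the metrics in $\mathfrak M_g$ have uniformly bounded conformal factors and volumes. For an open dense set of metrics on $M$, the set $\mathcal S_g$ is finite.
\item[(b)] If $5\leq n\leq10$, the torus $T^n$ carries a smooth metric $g$ with nowhere vanishing Weyl tensor and a sequence $g_j\in\mathfrak M_g$ with $\operatorname{Vol}(T^n,g_j)\to\infty$.
\end{enumerate}
\end{theoremletter}

Thus the maximum principle can be removed from the theorem of Li and Xiong exactly when $n\geq11$. In contrast with the known thresholds, it is the low dimensions that are noncompact.

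Part (a) comes from a purely local estimate, valid at all orders. Set
\[
\sigma=\frac{a(a+2)}{a+1},\qquad \gamma=\frac{a\sigma}{\sigma-4}=\frac{a^2(a+2)}{a^2-2a-4}.
\]
Then $a<\sigma<2a$. Moreover $\sigma>4$ if $n\geq2k+7$, and $\sigma<4$ otherwise.

\begin{theoremletter}\label{thmB}
Let $k\geq2$.
\begin{enumerate}
\item[(a)] Let $n\geq2k+7$, and let $K$ be a compact subset of a Riemannian manifold $(M^n,g)$ on which the Weyl tensor does not vanish. There are $C,r_0>0$ such that, for $x\in K$ and $r\leq r_0$, every nonnegative $C^{2k}$ solution of $P_gu=\pm u^p$ in $B_r(x)$ satisfies
\[
u(x)\leq Cr^{-\gamma}.
\]
The same constants work for all metrics in a $C^\infty$ neighborhood of $g$.
\item[(b)] Let $x\in\mathbb S^2\times\R^{n-2}$. If $2k<n\leq2k+6$, there are positive solutions $u_i$ of $P_gu=u^p$ in a fixed ball about $x$ with $u_i(x)\to\infty$. If $n\geq2k+7$, the exponent $\gamma$ in \textup{(a)} cannot be lowered on this manifold.
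\end{enumerate}
\end{theoremletter}

\begin{theoremletter}\label{thmC}
Let $k\geq2$, and let $M$ be closed of dimension $n\geq2k+7$.
\begin{enumerate}
\item[(a)] If $g$ has nowhere vanishing Weyl tensor and $g_i\to g$ in $C^\infty$, then every sequence $(u_i,\kappa_i)\in\mathcal S_{g_i}$ subconverges in $C^{2k}(M)\times\R$ to an element of $\mathcal S_g$.
\item[(b)] For a $C^\infty$ open and dense set of metrics $g$, the set $\mathcal S_g$ is finite and its elements are nondegenerate. In particular, $[g]$ contains only finitely many unit volume metrics of constant $Q$-curvature of order $2k$.
\end{enumerate}
\end{theoremletter}

We make no assertion about existence or about lower bounds for $u$. For $k\geq3$ we prove that the dimension $2k+7$ is optimal only for the interior estimate.

\subsection{Background on the Yamabe problem}

For the conformal Laplacian the maximum principle is automatic. Li and Zhang \cite{LZ} and Marques \cite{Ma} showed that the Weyl tensor vanishes at blow-up points when $n\geq6$. Khuri, Marques and Schoen \cite{KMS} proved compactness for $n\leq24$ and deduced finiteness for generic conformal classes. Brendle \cite{Br} and Brendle and Marques \cite{BM} disproved compactness for $n\geq25$, and Gong and Li \cite{GoLi} obtained unbounded volumes. Theorem \ref{thmC} is the analogue of the generic part of this theory. Theorem \ref{thmA}(b) has no second order counterpart.

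\subsection{Strategy of the proof}

A bubble of scale $\lambda$ feels two forces. The Weyl tensor exerts one of size $\lambda^4$. The rest of the solution, with value $\beta$ at the center, exerts one of size $\lambda^a\beta$. Comparisons of this kind appear in \cite{Dr} and \cite{H1,H2}. When $\beta\geq0$ the two forces have the same sign, and this is how the maximum principle excludes blow-up.

In general $\beta$ can be negative, but not by much. For $k\geq2$ the Green's kernel is strictly superharmonic near the diagonal, so every nonnegative solution satisfies $\Delta u\leq C$. (A similar one-sided bound is classical for the biharmonic obstacle problem \cite{Fr}.) Averaging $u\geq0$ at distance $\rho$ from the bubble gives $\beta\geq-C(\lambda^a\rho^{-2a}+\rho^2)$, and the best $\rho$ gives $\lambda^a\beta\geq-C\lambda^\sigma$. Hence the Weyl tensor wins when $\sigma>4$. To make this rigorous we compare $u$ with a single corrected bubble. By convexity of $t\mapsto t^p$, all other bubbles enter through a superharmonic function. We therefore need no energy bound and no analysis of clusters.

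For Theorem \ref{thmA}(b) we find a nonnegative function that vanishes on a hypersurface and solves the equation with a positive measure added there. We then replace the measure by a fine lattice of bubbles. Lattices of bubbles occur for prescribed scalar curvature in \cite{LWX}. Here the positivity of the solution depends on the choice of the lattice. The finite dimensional reduction that we use is of the type found in \cite{Br,WZ,CS}, and the local integral representation follows \cite{LX}.

\subsection{Organization of the paper}

Section \ref{s2} contains preliminaries, and Section \ref{s3} constructs the corrected bubble. Theorem \ref{thmB} is proved in Section \ref{s4} and Theorem \ref{thmC} in Section \ref{s5}. Section \ref{s6} prepares the torus example, and Section \ref{s7} completes the proof of Theorem \ref{thmA}.

\section{Preliminaries}\label{s2}

We write $\ly=(1+|y|^2)^{1/2}$, and $\av_\rho$ for the average over $B_\rho=B_\rho(0)\subset\R^n$. A function or matrix field is \emph{even} if it is invariant under $y\mapsto-y$. Fix a radial cutoff $\chi$, equal to $1$ on $B_{3/2}$ and supported in $B_{7/4}$.

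\subsection{Normal form of the metric}\label{s21}

Let $\mathcal H_\epsilon$ be the set of smooth trace-free symmetric matrix fields $h$ on $\R^n$, supported in $B_2$, with $\|h\|_{C^{4k}}\leq\epsilon$. The metric $e^h$ has volume form $dx$. We denote its GJMS operator by $P_h$, so that $P_0=(-\Delta)^k$. The coefficient of $\partial^\alpha$ in $P_h$ is a polynomial in the derivatives of $h$, of total order $2k-|\alpha|$, with coefficients smooth in $h$. We write
\[
P_h=P_0+P'[h]+P''[h]+\cdots,\qquad [h](y)=\sum_{j\leq2k}\ly^j|\partial^jh(y)|,
\]
where $P'[h]$ is linear and $P''[h]$ is quadratic in $h$. Both are formally self-adjoint.

Near a point of a Riemannian manifold, a conformal change and a choice of coordinates bring the metric to the form $e^{\hat h}$, with $\hat h$ trace-free and
\begin{equation}\label{H}
\hat h(z)=H(z)+O(|z|^3),\qquad H_{ij}(z)=-\tfrac13W_{iljm}z^lz^m .
\end{equation}
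Here $W$ is the Weyl tensor at the point, and all bounds are locally uniform in the point and the metric \cite{LP}. For small $r$ we have $h(z)=\chi(z)\hat h(rz)\in\mathcal H_{Cr^2}$. A solution of $P_gu=\pm u^p$ becomes a solution for $P_h$ in $B_{3/2}$, after multiplication by $r^a$ and by a function bounded above and below.

For $0<\lambda\leq1$ we put $\tilde h(y)=h(\lambda y)$ and $\tilde P=P_{\tilde h}$. For the field $h$ just defined,
\begin{equation}\label{hsize}
[\tilde h]\leq Cr^2\lambda^d\ly^d\qquad(0\leq d\leq2).
\end{equation}

\subsection{The local Green's function}

Let $G_0(x,y)=c_{n,k}|x-y|^{-2a}$ be the fundamental solution of $P_0$. For a kernel $G$ we write $G[f]=\int G(\cdot,y)f(y)\,dy$.

\begin{lemma}\label{green}
For small $\epsilon$ and $h\in\mathcal H_\epsilon$, the operator $P_h$ has a fundamental solution $G$ on $\R^n$ with $|G-G_0|\leq C\epsilon G_0$. Moreover, $\Delta_xG(\cdot,y)\leq0$ in $B_2$ for every $y\in B_2$.
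\end{lemma}

\begin{proof}
Let $\Gamma(x,y)=c_{n,k}\langle e^{h(x)}(x-y),x-y\rangle^{-a}$. Then $P_h\Gamma(\cdot,y)=\delta_y-\mathcal K(\cdot,y)$, where
\[
|\mathcal K(x,y)|\leq C\epsilon\,1_{B_2}(x)\big(|x-y|^{1-n}+|x-y|^{-2a}\big).
\]
Treating separately the region $|x-z|\geq|x-y|/2$ and its complement, we find
\[
\int G_0(x,z)|\mathcal K(z,y)|\,dz\leq C\epsilon G_0(x,y).
\]
So the Neumann series $G=\sum_{j\geq0}\Gamma\mathcal K^j$ converges and satisfies the first estimate.

For $x,y\in B_2$ we have $P_h(G-G_0)=O(\epsilon|x-y|^{-n})$ away from the diagonal. Interior estimates give $|\nabla_x^j(G-G_0)|\leq C\epsilon|x-y|^{-2a-j}$ for $j\leq2$. Finally,
\[
\Delta_x|x-y|^{-2a}=-4a(k-1)|x-y|^{-2a-2}
\]
is negative and locally integrable, because $k\geq2$.
\end{proof}

The rescaled kernel $\tilde G(x,y)=\lambda^{2a}G(\lambda x,\lambda y)$ is a fundamental solution of $\tilde P$, and again $|\tilde G-G_0|\leq C\epsilon G_0$. We shall often use the bound $\av_\rho G_0(\cdot,y)\leq C(\rho+|y|)^{-2a}$.

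\begin{lemma}\label{rep}
If $h\in\mathcal H_\epsilon$, $u\geq0$ and $P_hu=\pm u^p$ in $B_1$, then $\int_{B_{3/4}}u^p\leq C$ and
\[
u=\pm G[1_{B_{3/4}}u^p]+\beta,\qquad\|\beta\|_{C^2(B_{1/2})}\leq C.
\]
\end{lemma}

\begin{proof}
Test the equation with $\zeta^m$, where $\zeta$ is a cutoff and $m$ is large. This gives
\[
\int u^p\zeta^m\leq C\int u\zeta^{m-2k}\leq C\Big(\int u^p\zeta^m\Big)^{1/p}.
\]
Hence $\beta$ is bounded in $L^1(B_{3/4})$, and $P_h\beta=0$ there.
\end{proof}

\subsection{The standard bubble}

Let $U=c\ly^{-2a}$, with $c>0$ chosen so that $P_0U=U^p$, and put $U_{\xi,\mu}=\mu^{-a}U((\cdot-\xi)/\mu)$. Let $Z_0=\partial_\mu U_{\xi,\mu}$ and $Z_j=\partial_{\xi_j}U_{\xi,\mu}$, evaluated at $(\xi,\mu)=(0,1)$. With $I=\int U^p$ we have $\int U_{\xi,\mu}^p=\mu^aI$, and so
\begin{equation}\label{aI}
\int pU^{p-1}Z_0=aI>0,\qquad \int pU^{p-1}Z_j=0\quad(j\geq1).
\end{equation}
Fix $\psi_0,\dots,\psi_n\in C_c^\infty(B_1)$ with $\int\psi_iZ_j=\delta_{ij}$, where $\psi_0$ is even and the others are odd.

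Let $T\varphi=G_0[pU^{p-1}\varphi]$. Under stereographic projection and the substitution $\varphi\mapsto\varphi/U$, this is a multiple of the inverse GJMS operator of the round sphere. It is therefore compact, and its fixed vectors are the first spherical harmonics. Thus every solution of $\varphi=T\varphi$ with $\int U^p|\varphi|<\infty$ is a combination of the $Z_j$.

\begin{lemma}\label{liou}
If $v\geq0$ is bounded, $v\not\equiv0$ and $P_0v=\pm v^p$ in $\R^n$, then the sign is $+$ and $v=U_{\xi,\mu}$ for some $(\xi,\mu)$.
\end{lemma}

\begin{proof}
Lemma \ref{rep} and scaling give $\av_\rho v^p\leq C\rho^{-ap}$. Hence the averages of $v$ and of $G_0[v^p]$ are $O(\rho^{-a})$, and the polyharmonic function $v\mp G_0[v^p]$ vanishes. The sign is therefore $+$. The locally bounded positive solutions of $v=G_0[v^p]$ are the bubbles, by \cite{CLO,Li}.
\end{proof}

By the structure of $P_h$, if $[h]$ is bounded and $\varphi\in\{U,Z_0,\dots,Z_n\}$, then
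\begin{equation}\label{rem}
\text{the remainder of $P_h\varphi$ after order $l$ in $h$ is }O\big([h]^{l+1}\ly^{-n}\big),\qquad l=0,1,2.
\end{equation}

\begin{lemma}\label{var}
\textup{(a)} If $h$ is trace-free with compact support, then $\int UP'[h]U=\int Z_jP'[h]U=0$.

\textup{(b)} If $H$ is as in \eqref{H}, then $P'[H]U=0$.

\textup{(c)} If $a>2$ and $H\neq0$, then $\int Z_0P''[H]U<0$.
\end{lemma}

\begin{proof}
(a) The integral $\int U_{\xi,\mu}P'[h]U_{\xi,\mu}$ is the first variation of $\int P_g1\,dv_g$ at a round metric, in a trace-free direction. By symmetry, the gradient of this functional at a round metric is a multiple of the metric. So the integral vanishes, and we may differentiate in $(\xi,\mu)$.

(b) By $O(n)$ equivariance, $P'[H]U(y)$ is a combination of complete contractions of $W$ with $y$ and the Euclidean metric. All of these vanish.

(c) For $n>2k+4$, Mazumdar and Vétois \cite{MV} expand the quotient $\int uP_gu/\|u\|_{p+1}^2$ on a truncated bubble of scale $\mu$ in conformal normal coordinates. They show that it equals its value on the sphere minus $C(n,k)|W|^2\mu^4+o(\mu^4)$, with $C(n,k)>0$. By (a) and \eqref{rem}, the coefficient of $\mu^4$ is a positive multiple of $\int UP''[H]U$, which is therefore negative. Since $\int U_{0,\mu}P''[H]U_{0,\mu}$ is homogeneous of degree $4$ in $\mu$, we have $\int Z_0P''[H]U=2\int UP''[H]U$.
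\end{proof}

\section{Lyapunov--Schmidt Reduction}\label{s3}

We now correct the bubble for the metric and for a background function $b$. Put $f_b(t)=(t+b)_+^p-b_+^p$.

\begin{proposition}\label{LS}
There are small constants $\eta,\epsilon_0>0$ with the following property. Let $\epsilon\leq\epsilon_0$, $h\in\mathcal H_\epsilon$ and $0<\lambda\leq1$, and let $b$ be continuous with $|b|\leq\epsilon\lambda^a1_{B_{2/\lambda}}$. Then there is a unique pair $(w,c)$, with $c\in\R^{n+1}$ and $\sup|w|/U+|c|\leq\eta$, such that $V=U+w$ satisfies
\begin{equation}\label{V}
V=\tilde G\big[f_b(V)+c\cdot\psi\big],\qquad\int w\psi_j=0\quad(0\leq j\leq n).
\end{equation}
Moreover, $\sup|w|/U+|c|\to0$ uniformly as $\epsilon\to0$, and $(V,c)$ depends continuously on $(\lambda,b)$. If $h$ and $b$ are even, then $V$ is even and $c_1=\dots=c_n=0$.
\end{proposition}

\begin{proof}
Use the norm $\sup|w|/U$. By the Fredholm alternative, $(w,c)\mapsto w-Tw-G_0[c\cdot\psi]$ is an isomorphism when $w$ is restricted by the orthogonality conditions. Equation \eqref{V} reads
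\[
w-Tw-G_0[c\cdot\psi]=(\tilde G-G_0)[f_b(U+w)+c\cdot\psi]+G_0[f_b(U+w)-U^p-pU^{p-1}w].
\]
For $|w|\leq\eta U$ and any $\eta'>0$ we have
\[
|f_b'(U+w)-pU^{p-1}|\leq C\eta U^{p-1}+C_\eta|b|^{p-1},\qquad
|f_b(U)-U^p|\leq\eta'U^p+C_{\eta'}|b|^{p-1}U.
\]
Also $|b|^{p-1}\leq\epsilon^{p-1}\lambda^{2k}1_{B_{2/\lambda}}$, and
\begin{equation}\label{kato}
G_0[U^p]=U,\qquad G_0[\lambda^{2k}1_{B_{2/\lambda}}U]\leq CU.
\end{equation}
The last bound at a point $y$ follows by treating separately the region $|y-z|\geq\ly/4$ and its complement. So the right side is a contraction for small $\eta$ and then small $\epsilon$, and it tends to zero at $(w,c)=0$ as $\epsilon\to0$. The remaining claims follow from uniqueness and elliptic compactness.
\end{proof}

Next we estimate the multipliers $c_j$. Let $\|\cdot\|_k$ and $\|\cdot\|_{-k}$ be the norms of $\dot H^k(\R^n)$ and its dual, and put $e=f_b(V)-V^p$. For the rest of the section assume that
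\begin{equation}\label{delta}
[\tilde h]\leq C\delta\ly^d\qquad\text{for some fixed }d<a.
\end{equation}

\begin{lemma}\label{mult}
We have $\|w\|_k\leq C\|(\tilde P-P_0)U\|_{-k}+C\|e\|_{-k}\leq C\delta+C\|e\|_{-k}$, and
\[
c_j=\int Z_jP''[\tilde h]U-\int Z_je+O\Big(\delta\|w\|_k+\|w\|_k^2+\int[\tilde h]^3\ly^{-n-2a}\Big).
\]
The first and last integrals are $O(\delta^2)$.
\end{lemma}

\begin{proof}
Since $V=O(|y|^{-2a})$ and $\tilde P=P_0$ near infinity, $w\in\dot H^k$. It satisfies
\[
(P_0-pU^{p-1})w-c\cdot\psi=-(\tilde P-P_0)U-(\tilde P-P_0)w+N+e,
\]
where $|N|\leq CU^{p-2}w^2\leq C\eta U^{p-1}|w|$. The left side is invertible under the orthogonality conditions. The operator $\tilde P-P_0:\dot H^k\to\dot H^{-k}$ has norm at most $C\epsilon$: this is clear for $\lambda=1$, and the norm is scale invariant. This gives the first inequality.

Because $d<a$, the function $\ly^{d-n}$ lies in $L^{2n/(n+2k)}$. So \eqref{rem} gives $\|(\tilde P-P_0)\varphi\|_{-k}\leq C\delta$ for $\varphi=U,Z_j$. Now test the equation with $Z_j$, and use Lemma \ref{var}(a) and \eqref{rem}. The last claim holds because $[\tilde h]$ is bounded and $\ly^{2d-n-2a}$ is integrable.
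\end{proof}

The next two lemmas concern sequences of data, and compute the two forces on the bubble.

\begin{lemma}\label{weyl}
Let $a>2$, $d=2$, $b=0$ and $\delta\to0$. Suppose that $\tilde h/\delta\to H\neq0$ in $C^{2k}_{\rm loc}$, with $H$ as in \eqref{H}. Then $\|w\|_k\to0$, $|c|\leq C\delta^2$, and $c_0/\delta^2$ has a negative limit.
\end{lemma}

\begin{proof}
By Lemma \ref{var}(b) and dominated convergence, $(\tilde P-P_0)U=o(\delta)$ in $L^{2n/(n+2k)}$. So $\|w\|_k=o(\delta)$. Lemma \ref{mult} and dominated convergence give $c_j/\delta^2\to\int Z_jP''[H]U$. Now apply Lemma \ref{var}(c).
\end{proof}

\begin{lemma}\label{back}
Suppose that $\nu\to0$, $\delta^2\leq C\nu$, $|b|\leq C\nu\ly^2$, that $b-b(0)=o(\nu)$ locally uniformly, and that
\begin{equation}\label{tail}
\int_{\{|b|>U\}}U^2|b|^{p-1}=o(\nu).
\end{equation}
Then $c_0=-aI\,b(0)+O(\delta^2)+o(\nu)$.
\end{lemma}

\begin{proof}
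Where $|b|\leq U$ we have $|e|\leq CU^{p-1}|b|\leq C\nu U^{p-1}\ly^2$. Elsewhere $|e|\leq CU|b|^{p-1}$. Note that $U^p\ly^2$ is integrable, since $k\geq2$. Thus $\int U|e|=O(\nu)$ and $e\to0$ locally uniformly, so $G_0[e]\to0$ pointwise. Also $|G_0[e]|\leq CU$ by \eqref{kato}. Dominated convergence and \eqref{tail} give
\[
\|e\|_{-k}^2=\int e\,G_0[e]=o(\nu).
\]
Hence $\|w\|_k^2\leq C\delta^2+o(\nu)$, and $V\to U$ in measure. Dominated convergence and \eqref{aI} now give $\int Z_0e=aI\,b(0)+o(\nu)$. We conclude by Lemma \ref{mult}.
\end{proof}

\section{The interior estimate}\label{s4}

\subsection{Proof of Theorem \ref{thmB}(a)}

Choose $r_0\leq1$ so small that the normal form of Section \ref{s21} is available, and the Weyl tensor is bounded away from zero, on the $2r_0$-neighborhood of $K$. Suppose that there are metrics $g_i\to g$, points $x_i\in K$, radii $r_i\leq r_0$ and solutions $u_i$ in $B_{r_i}(x_i)$ with $r_i^\gamma u_i(x_i)\to\infty$. We pass to subsequences freely.

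\medskip\noindent\textbf{Step 1: the bubble.}
Since $\gamma>a$, we have $r_i^au_i(x_i)\to\infty$. Rescaling at a maximum point of $(r_i/2-\operatorname{dist}(x_i,\cdot))^au_i$ yields a nonzero bounded entire solution. By Lemma \ref{liou}, the sign in the equation is $+$ and the limit is a bubble. So $u_i$ has a local maximum point in $B_{r_i/2}(x_i)$, of height at least $u_i(x_i)/2$, about which its rescalings converge to $U$. Put the metric in normal form at this point, with $r=r_i/4$, and drop the index $i$.

We now have $h\in\mathcal H_\epsilon$, a nonnegative solution of $P_hu=u^p$ in $B_{3/2}$, and $\lambda\to0$, such that
\[
v(y)=\lambda^au(\lambda y)\to U\quad\text{in }C^2_{\rm loc}(\R^n).
\]
By the implicit function theorem, after a translation by $o(\lambda)$ and a change of $\lambda$ by a factor $1+o(1)$, we may assume that $\int(v-U)\psi_j=0$ for all $j$.

Put $\delta=(r\lambda)^2$. Then \eqref{delta} holds with $d=2$, and $\tilde h/\delta\to H\neq0$ in $C^{2k}_{\rm loc}$. Our assumption says that $(r\lambda)^a=o(r^\gamma)$, which is equivalent to $\lambda^\sigma=o(\delta^2)$. Set $R=\lambda^{-\sigma/(2a)}$. Then $R\to\infty$, $\lambda R\to0$, and
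\begin{equation}\label{R}
R^{-2a}=\lambda^{a+2}R^2=\lambda^\sigma=o(\delta^2).
\end{equation}
Let $(V,c)$ be given by Proposition \ref{LS} with $b=0$, and define
\[
\phi=v-V,\qquad\Theta=\delta^2+\sup_{1\leq\rho\leq R}\av_\rho|\phi|.
\]
By Lemma \ref{weyl}, $|c|\leq C\delta^2$ and $c_0\leq-\delta^2/C$.

\medskip\noindent\textbf{Step 2: a substitute for the maximum principle.}
Let $\Phi=\tilde G[1_{B_R}pV^{p-1}\phi-c\cdot\psi]$. A dyadic decomposition gives, for $\rho\geq1$,
\begin{equation}\label{dyad}
\int_{B_R}(\rho+|z|)^{-2a}U^{p-1}|\phi|\,dz\leq C\Theta\sum_{j\geq0}(\rho+2^j)^{-2a}2^{j(2a-2k)}\leq\frac{C\Theta}{\rho}.
\end{equation}
Hence $\av_\rho|\Phi|\leq C\Theta/\rho$. We claim that
\begin{equation}\label{dec}
\phi=\Phi+S+o(\Theta)\quad\text{uniformly in }B_R,\qquad S\geq0,\quad\Delta S\leq0.
\end{equation}

Put $f=1_{B_R}(V^p+pV^{p-1}\phi)$ and $S_0=v-\tilde G[f]$. By convexity, $f\leq1_{B_R}v^p$. By Lemma \ref{rep},
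\[
S_0=\tilde G\big[1_{B_{3/(4\lambda)}}v^p-f\big]+\lambda^a\beta(\lambda\,\cdot).
\]
The density in brackets is nonnegative, so Lemma \ref{green} gives $\Delta S_0\leq C\lambda^{a+2}$ in $B_{2R}$. On $\partial B_{2R}$ we use $v\geq0$, \eqref{R} and \eqref{dyad} to get
\[
S_0\geq-CR^{-2a}\int|f|\geq-CR^{-2a}-C\Theta/R=-o(\Theta).
\]
Add to $S_0$ the function $C\lambda^{a+2}(4R^2-|y|^2)$ and a constant of size $o(\Theta)$. This produces a nonnegative superharmonic function $S$ on $B_{2R}$, and $S-S_0=o(\Theta)$ by \eqref{R}. Finally, \eqref{V} gives
\[
\phi=\Phi+S_0-\tilde G[1_{\R^n\setminus B_R}V^p],
\]
and the last term is $O(R^{-n})=o(\Theta)$. This proves \eqref{dec}.

\medskip\noindent\textbf{Step 3: the limit.}
We have $\tilde P\phi=q\phi-c\cdot\psi$, where $q$ is locally bounded and tends to $pU^{p-1}$ locally in measure. By interior estimates, $\phi/\Theta\to\hat\phi$ locally uniformly and $c/\Theta\to\hat c$, where
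\[
P_0\hat\phi=pU^{p-1}\hat\phi-\hat c\cdot\psi,\qquad\av_\rho|\hat\phi|\leq1\quad(\rho\geq1),\qquad\int\hat\phi\psi_j=0.
\]
As in \eqref{dyad}, the averages of $|T\hat\phi-G_0[\hat c\cdot\psi]|$ are $O(1/\rho)$. A polyharmonic function whose absolute value has bounded averages is constant. Therefore
\[
\hat\phi=T\hat\phi-G_0[\hat c\cdot\psi]+\hat m
\]
for some $\hat m\in\R$. By \eqref{dec}, for each fixed $\rho\geq1$,
\begin{equation}\label{avS}
|\av_\rho S/\Theta-\hat m|\leq C/\rho+o(1).
\end{equation}
Since $S\geq0$, it follows that $\hat m\geq0$.

Multiply the equation for $\hat\phi$ by $pU^{p-1}Z_0$ and integrate. Using $TZ_0=Z_0$ and \eqref{aI}, we get $\hat c_0=aI\hat m\geq0$. But $c_0\leq-\delta^2/C$. Therefore $\delta^2=o(\Theta)$, and so $\hat c=0$ and $\hat m=0$. Then $\hat\phi=T\hat\phi$, and the orthogonality conditions give $\hat\phi=0$.

Fix $\rho_0\geq1$. For $1\leq\rho\leq\rho_0$ we now have $\av_\rho|\phi|=o(\Theta)$. For $\rho_0\leq\rho\leq R$, superharmonicity and \eqref{avS} give
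\[
\av_\rho S\leq\av_{\rho_0}S\leq(C/\rho_0+o(1))\Theta.
\]
By \eqref{dec}, $\av_\rho|\phi|$ obeys a bound of the same form. Hence $\Theta\leq(C/\rho_0+o(1))\Theta$, which is absurd for large $\rho_0$. \qed

\subsection{Proof of Theorem \ref{thmB}(b)}

The Weyl tensor of $\mathbb S^2\times\R^{n-2}$ is parallel and nonzero. The geodesic symmetry at $x$ is an isometry, so we may take $\hat h$, and hence $h$, to be even.

We first construct the background. Fix a small $\epsilon_1>0$, let $r$ be small, and let $|\tau|\leq\epsilon_1$. The function $\beta_0=\tau+\epsilon_1|z|^2$ satisfies $P_0\beta_0=0$, since $k\geq2$. The contraction principle in $C^2(B_2)$ solves
\[
\beta=\beta_0+G[\chi(\beta_+^p-P_h\beta_0)],\qquad\|\beta-\beta_0\|_{C^2}\leq C(\epsilon_1^p+r^2\epsilon_1).
\]
Thus $\beta$ is even, $P_h\beta=\beta_+^p$ in $B_{3/2}$, and
\[
\tfrac12\epsilon_1|z|^2\leq\beta(z)-\beta(0)\leq2\epsilon_1|z|^2.
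\]
As $\tau$ varies, $\beta(0)$ covers $[-\epsilon_1/2,\epsilon_1/2]$ continuously.

Apply Proposition \ref{LS} with $b(y)=\lambda^a(\chi\beta)(\lambda y)$, and set $u=\beta+\lambda^{-a}V(\cdot/\lambda)$. If $c_0=0$, then $P_hu=u_+^p$ in $B_{3/2}$. Moreover,
\[
u\geq\beta(0)+\tfrac12\epsilon_1|z|^2+C^{-1}\lambda^a(\lambda+|z|)^{-2a}\geq\beta(0)+2\epsilon_2\lambda^{\sigma-a}
\]
for some $\epsilon_2>0$. So $u>0$ when $|\beta(0)|\leq\epsilon_2\lambda^{\sigma-a}$, and we restrict to this range.

We apply Lemma \ref{back} with $\nu=\lambda^\sigma$ and $\delta=r^2\lambda^d$. Here $d=2$ if $a>2$, and $d\in(\sigma/2,a)$ if $a\leq2$. With $R$ as in \eqref{R}, the set $\{|b|>U\}$ lies in $\{R/C\leq|y|\leq2/\lambda\}$, where $|b|\leq C\lambda^{a+2}|y|^2$. So the integral in \eqref{tail} is at most $C(R^{-n}+\lambda^{2a})|\log\lambda|=o(\nu)$.

Suppose that $\delta^2\leq\epsilon_3\lambda^\sigma$ with $\epsilon_3$ small, and that $\lambda$ is small. Then $c_0$ has opposite signs at $\beta(0)=\pm\epsilon_2\lambda^{\sigma-a}$, so it vanishes in between. This gives a positive solution on the manifold, in a ball of radius $r$ about $x$, whose value at $x$ is comparable to $(r\lambda)^{-a}$.

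If $n\leq2k+6$, then $2d>\sigma$. We may fix $r$ and let $\lambda\to0$. If $n\geq2k+7$, we take $\lambda^{\sigma-4}=r^4/\epsilon_3$ and let $r\to0$. Then $(r\lambda)^{-a}$ is comparable to $r^{-\gamma}$. \qed

\section{Compactness and generic finiteness}\label{s5}

\begin{proof}[Proof of Theorem \ref{thmC}(a)]
Theorem \ref{thmB}(a), applied to $|\kappa_i|^{1/(p-1)}u_i$, gives $|\kappa_i|u_i^{p-1}\leq C$. The normalization bounds $\max u_i$ from below, so $\kappa_i$ is bounded. Since $|P_{g_i}u_i|\leq Cu_i$ and $\|u_i\|_{p+1}=1$, elliptic estimates bound $u_i$ in $C^{2k,1/2}$.
\end{proof}

For part (b) we need to know that variations of the metric are effective. Define a symmetric tensor $\mathcal E_g(u,\varphi)$ by
\[
\int\varphi\,\frac{d}{dt}\Big|_{t=0}P_{g+th}u\;dv_g=\int\langle\mathcal E_g(u,\varphi),h\rangle\,dv_g
\]
for all $h$ with compact support. It is a differential expression of total order $2k$ in $(g,u,\varphi)$. We show that the equation $\mathcal E_g(u,\varphi)=0$ restricts the jets of $g$, in the spirit of \cite{BCS}.

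\begin{lemma}\label{hess}
On the flat torus let $h=\cos(x^n)D$, where $D\neq0$ is a constant trace-free symmetric matrix with $D\partial_n=0$. Then $\int P_{th}1\,dx=\alpha|D|^2t^2+O(t^3)$, with $\alpha=\alpha(n,k)\neq0$.
\end{lemma}

\begin{proof}
Let $g_+=\varrho^{-2}(d\varrho^2+g_\varrho)$ be the formal Poincaré--Einstein metric with $g_0=e^{th}$. It is even in $\varrho$ and determined through order $\varrho^{2k}$ \cite{FG}. Choose an even polynomial $F=1+\dots+F_{k-1}\varrho^{2k-2}$ such that
\[
\varrho^{-a}\big(\Delta_{g_+}+a(n-a)\big)(\varrho^aF)=O(\varrho^{2k}).
\]
The coefficient of $\varrho^{2k}$ is then a nonzero universal multiple of $P_{th}1$ \cite{GZ}.

The linearized Einstein equation gives $g_\varrho=I+t\phi(\varrho)h+O(t^2)$, where $\phi(0)=1$ and $\phi''-(n-1)\phi'/\varrho=\phi$. The coefficients of $\phi=\sum\phi_j\varrho^{2j}$ satisfy $2j(2j-n)\phi_j=\phi_{j-1}$. So $(-1)^j\phi_j>0$ for $j\leq k$.

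The function $\omega=\frac12\log\det g_\varrho=\sum\omega_j\varrho^{2j}$ is $O(t^2)$. The normal component of the Einstein equation reads $\omega''-\omega'/\varrho=-\frac14|g_\varrho'|^2$. Hence
\[
4k(k-1)\,\omega_k=-t^2|h|^2\sum_{i=1}^{k-1}i(k-i)\phi_i\phi_{k-i}+O(t^3).
\]
All terms of the sum have the same sign. Finally $F=1+O(t^2)$, so the coefficient of $\varrho^{2k}$ above is $2ka\,\omega_k+\Delta F_{k-1}+O(t^3)$. Integrate over the torus.
\end{proof}

\begin{lemma}\label{jets}
For large $N$ there is a null set $\mathcal Z$ of $N$-jets of metrics at $0\in\R^n$ with the following property. If $u,\varphi$ are smooth, $u(0)\varphi(0)\neq0$, and $\mathcal E_g(u,\varphi)=0$ near $0$, then the $N$-jet of $g$ at $0$ lies in $\mathcal Z$.
\end{lemma}

\begin{proof}
Let $I,J$ denote pairs of indices. Since the total order is $2k$, we have
\[
\mathcal E_J=u\varphi\sum_Is_{JI}(g)\,\partial_n^{2k}g_I+\text{terms containing no }\partial_n^{2k}g_I.
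\]
The matrix $s$ is the symbol at $dx^n$ of the linearization of $g\mapsto\mathcal E_g(1,1)$ at a flat metric. By Lemma \ref{hess}, it is definite on the matrices $D$ considered there. So it has rank at least $3$, and by naturality this holds for every value of $g$.

Choose a $3\times3$ minor that does not vanish at $g(0)$. We can solve three of the equations for the derivatives $\partial_n^{2k}g_I$ of three components $g_I$. Now differentiate, and argue by induction on the number of $x^n$-derivatives. The numbers $\partial^\alpha g_I(0)$, with $\alpha_n\geq2k$ and $|\alpha|\leq N$, are then smooth functions of the remaining part of the $N$-jet of $g$ and of the $N$-jets of $u$ and $\varphi$.

This determines $3\binom{N-2k+n}{n}$ coordinates at the cost of $2\binom{N+n}{n}$ new parameters. For large $N$ the first number is larger. So the jets in question lie in finitely many smooth images of manifolds of lower dimension.
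\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(b)]
Fix $q>n$. For each $g$, consider the $C^1$ map
\[
\Psi_g(u,\kappa)=\Big(P_gu-\kappa u_+^p,\ \int u_+^{p+1}dv_g-1\Big),\qquad W^{2k,q}\times\R\to L^q\times\R.
\]
It is Fredholm of index zero. Call an element of $\mathcal S_g$ \emph{nondegenerate} if $D\Psi_g$ is invertible there. Let $\mathcal O$ be the set of metrics with nowhere vanishing Weyl tensor for which all elements of $\mathcal S_g$ are nondegenerate. By part (a), $\mathcal O$ is open, and $\mathcal S_g$ is finite for $g\in\mathcal O$. It remains to prove density.

Metrics with nowhere vanishing Weyl tensor are open and dense, by Thom transversality. Give $M$ a real analytic structure, in which analytic tensors are dense. Fix a countable dense set of points $x_l$, with a chart at each. There is a finite dimensional space of analytic symmetric tensors whose $N$-jets span at every point. Almost every perturbation in this space has jet outside $\mathcal Z$ at every $x_l$. Hence any metric can be approximated by an analytic metric $g$, with nowhere vanishing Weyl tensor, whose jets at all the $x_l$ lie outside $\mathcal Z$.

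We claim that the derivative of $\Psi$ in $(g,u,\kappa)$ is onto at every $(u,\kappa)\in\mathcal S_g$. Let $(\varphi,s)$ annihilate its range. Varying $\kappa$ and $u$ gives
\[
\int u^p\varphi=0,\qquad P_g\varphi-p\kappa u^{p-1}\varphi+(p+1)su^p=0.
\]
Pairing the second identity with $u$ shows that $s=0$. So $\varphi$ is continuous, and $u$ and $\varphi$ are smooth on $\{u>0\}$. Varying $g$ gives $\mathcal E_g(u,\varphi)=0$ on this set. By Lemma \ref{jets}, $u\varphi\equiv0$. Therefore $P_g\varphi=0$ on $M$, and $\varphi$ is analytic. It vanishes on the nonempty open set $\{u>0\}$, so $\varphi=0$. This proves the claim.

Since $\mathcal S_g$ is compact, a finite dimensional family of variations of $g$, say of dimension $m$, already makes the derivative onto along $\mathcal S_g$. Near $\mathcal S_g$, the zero set of $\Psi$ over this family is a $C^1$ manifold of dimension $m$. Sard's theorem applies to its projection to $\R^m$. By part (a), every sufficiently small regular value gives a metric in $\mathcal O$.
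\end{proof}

\section{The contact profile and the lattice}\label{s6}

From now on $k=2$ and $5\leq n\leq10$. In particular $a\leq3$ and $p>2$.

\subsection{A solution vanishing on a hypersurface}

For a lattice $\Lambda\subset\R^{n-1}$, we consider on $(\R/2\Z)\times(\R^{n-1}/\Lambda)$ the metrics
\begin{equation}\label{metric}
g=dt^2+\sum_ie^{2f_i(t)}dx_i^2,\qquad\sum_if_i=0,\quad f(-t)=f(t),\quad f(0)=0.
\end{equation}
Their Ricci tensor is diagonal, with eigenvalues $-|f'|^2$ and $-f_i''$, and $R_g=-|f'|^2$. By \eqref{QP}, $P_g$ acts on functions of $t$ as
\begin{equation}\label{Pbar}
\bar Pu=u''''+\alpha_4(|f'|^2u')'+a\Big(\frac{(|f'|^2)''}{2(n-1)}-\frac{2|f''|^2}{(n-2)^2}+\alpha_5|f'|^4\Big)u,
\end{equation}
with dimensional constants $\alpha_4,\alpha_5$.

\begin{lemma}\label{profile}
There is a smooth $f$ as in \eqref{metric}, vanishing near $t=0$, for which the problem
\begin{equation}\label{ode}
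\bar Pu=u_+^p\ \text{ on }(0,1),\qquad u(0)=u'(0)=u'(1)=u'''(1)=0
\end{equation}
has a nondegenerate solution $u_0$ with $u_0\geq t^2/C$ and $u_0'''(0)>0$.
\end{lemma}

\begin{proof}
First let $f=0$. Minimize $\int u''^2$ subject to $\int u_+^{p+1}=1$ and $u(0)=u'(0)=u'(1)=0$. A multiple of the minimizer is a solution $u_*$ of \eqref{ode}. Since $u_*'''\leq0$, the function $u_*'$ is concave. So it is positive in $(0,1)$, and $u_*''(0)>0>u_*''(1)$.

The solutions of the linearized equation with $z(0)=z'(0)=0$ are spanned by $z_1=tu_*'+\frac{4}{p-1}u_*$ and by the solution $z_2$ with $z_2''(0)=0$ and $z_2'''(0)=1$. We have
\[
z_1'(1)=u_*''(1)<0,\qquad z_1'''(1)=u_*(1)^p>0,\qquad z_2'(1)>0,\qquad z_2'''(1)>0.
\]
So $u_*$ is nondegenerate.

We now change the sign of $u'''(0)$. The infimum of $\int\tau^2\phi'^2/\int\phi^2$ over $C_c^\infty(0,\infty)$ is $1/4$, and $2(n-2)^2>n-1$. So there is $\phi$, supported in some interval $(0,\tau_0)$, with
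\[
\alpha:=\int\Big(\frac{(\phi^2)''}{2(n-1)}-\frac{2\phi'^2}{(n-2)^2}\Big)\tau^2\,d\tau>0.
\]
Fix a unit vector $D$ with $\sum D_i=0$ and a constant $L>0$. For small $s$, let $f'(t)=(L/s)^{1/2}\phi(t/s)D$ on $[0,1]$.

Solve the equation with initial data $(u,u',u'',u''')=(0,0,A,B)$. In the variable $\tau=t/s$, the lower order coefficients of \eqref{Pbar} are $O(s)$. So $u/s^2=A\tau^2/2+O(s)$ in $C^3[0,\tau_0]$. Integrating the equation once, we see that the data at $t=s\tau_0$ converge, as $s\to0$, to
\[
(0,\,0,\,A,\,B-\tfrac12aL\alpha A).
\]
The convergence is $C^1$ in $(A,B)$. Thus the shooting map converges in $C^1$ to the flat one composed with a shear. For small $s$, \eqref{ode} therefore has a nondegenerate solution $u_0$ that is $C^2$-close to $u_*$. Its third derivative at $0$ is close to $u_*'''(0)+\frac12aL\alpha u_*''(0)$, which is positive for large $L$.
\end{proof}

Extend $u_0$ evenly to $\R/2\Z$. Then
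\begin{equation}\label{u0}
\bar Pu_0=u_0^p+m_0\delta_0,\qquad m_0=2u_0'''(0^+)>0.
\end{equation}
By nondegeneracy, the map
\begin{equation}\label{lin}
(\varphi,m)\mapsto\big((\bar P-pu_0^{p-1})\varphi-m\delta_0,\ \varphi(0)\big)
\end{equation}
on even functions has an inverse that is bounded from $W^{-1,1}\times\R$ to $C^2\times\R$.

These properties of $u_0$ persist under small perturbations of $f$. In an orthonormal frame the Weyl tensor of \eqref{metric} has the components
\[
W_{titi}=-\frac{n-3}{n-2}f_i''-f_i'^2+\frac{|f'|^2}{n-1}.
\]
This vector takes values in a space of dimension $n-2\geq3$. So a generic small perturbation of $f$ makes it nowhere zero. We fix such a perturbation, and denote by $\epsilon_W$ the $C^8$ norm of $f$ on a fixed interval about $0$ where the original $f$ vanished. We can make $\epsilon_W$ as small as we like, while all other constants stay bounded.

\subsection{The choice of the lattice}

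On the flat cylinder $\R\times(\R^{n-1}/\Lambda)$, write $\bar\varphi$ for the average of $\varphi$ over the torus factor, and $\varphi^\perp=\varphi-\bar\varphi$. Let $\mathcal G=\mathcal G^\perp$ be the solution of $\Delta^2\mathcal G=\delta_0^\perp$ that decays at both ends. Put
\[
\mathcal G_*=\lim_{x\to0}\big(\mathcal G(0,x)-c_{n,2}|x|^{-2a}\big).
\]

\begin{lemma}\label{lattice}
For $5\leq n\leq10$ there is a lattice $\Lambda$ with $\mathcal G(0,x)>\mathcal G_*$ for all $x\notin\Lambda$.
\end{lemma}

\begin{proof}
The property is scale invariant, so we work with covolume one. Let $\theta(x,t)=\sum_{\ell\in\Lambda}e^{-\pi t|x-\ell|^2}$. Expressing $\Delta^{-2}$ through the heat kernel shows that $\mathcal G(0,x)-\mathcal G_*$ is a positive multiple of
\[
\int_0^\infty t^{a-1}\big(\theta(x,t)-\theta(0,t)+1\big)\,dt.
\]
Use Poisson summation for $t\leq1$, and $\theta(x,t)\geq0$ for $t\geq1$. The integral is then at least $1/a-\Sigma$, where
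\[
\Sigma=\sum_{\ell\in\Lambda^*\setminus0}(1-\cos2\pi\ell\cdot x)\int_1^\infty t^{1/2}e^{-\pi|\ell|^2t}dt+\sum_{\ell\in\Lambda\setminus0}\int_1^\infty t^{a-1}e^{-\pi|\ell|^2t}dt.
\]
For $\alpha>0$,
\[
e^{\alpha}\!\int_1^\infty t^{1/2}e^{-\alpha t}dt\leq\frac1\alpha+\frac1{2\alpha^2},\qquad
e^{\alpha}\!\int_1^\infty t^2e^{-\alpha t}dt=\frac1\alpha+\frac2{\alpha^2}+\frac2{\alpha^3}.
\]
For $\alpha\geq\pi,2\pi,3\pi$, the first bound is at most $0.369$, $0.172$, $0.112$, and the second is at most $0.586$, $0.218$, $0.132$. Call $\sum e^{-\pi|\ell|^2}$ the \emph{weight} of a set of vectors. The weights below are read off from the standard theta series \cite{CoS}.

\emph{$n\leq7$.} Take $\Lambda=\Z^{n-1}$. The vectors with $|\ell|^2=1$ have weight at most $0.519$, and the other nonzero vectors have weight at most $0.126$. Since $a\leq3/2$,
\[
\Sigma\leq3(0.369\cdot0.519+0.172\cdot0.126)<0.64<1/a.
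\]

\emph{$n=8$.} Take $E_7$, scaled to covolume one. The nonzero vectors of $\Lambda$ and of $\Lambda^*$ have $\pi|\ell|^2>5$, and in each lattice their weight is at most $0.44$. Since $e^\alpha\int_1^\infty te^{-\alpha t}dt\leq0.24$ for $\alpha\geq5$, we get $\Sigma\leq3\cdot0.24\cdot0.44<1/2$.

\emph{$n=9$.} Take $E_8$. The nonzero vectors have $|\ell|^2\geq2$ and weight at most $0.456$. So $\Sigma\leq0.456\,(2\cdot0.172+0.218)<2/5$.

\emph{$n=10$.} Take $E_8\oplus\Z$. The vectors with $|\ell|^2=1$, $|\ell|^2=2$ and $|\ell|^2\geq3$ have weights at most $0.0865$, $0.4482$ and $0.047$. Those with $|\ell|^2=2$ are the $240$ roots of $E_8$. They contain a system $\{e_i-e_j\}$ of type $A_8$, and
\[
\sum_{i\neq j}\cos2\pi(e_i-e_j)\cdot x=\Big|\sum_ie^{2\pi\sqrt{-1}\,e_i\cdot x}\Big|^2-9\geq-9.
\]
The Weyl group is transitive on the roots. Averaging over it, we see that the mean of $1-\cos2\pi\ell\cdot x$ over the roots is at most $1+9/72=9/8$. Therefore
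\[
\Sigma\leq0.0865\,(0.738+0.586)+0.4482\,(\tfrac98\cdot0.172+0.218)+0.047\,(0.224+0.132)<0.316<1/3.\qedhere
\]
\end{proof}

We fix such a lattice, scaled so that its nonzero vectors have length at least $10$. Its covolume is denoted by $|\Lambda|$.

\section{Proof of the main theorem}\label{s7}

Theorem \ref{thmA}(a) is the case $k=2$ of Theorems \ref{thmB}(a) and \ref{thmC}. We prove part (b) for the metric $g$ and the lattice $\Lambda$ of Section \ref{s6}.

Let $r=1/j$ with $j$ a large integer. We construct an even positive solution of $P_gu=u^p$, with one bubble, on
\[
M_r=(\R/2\Z)\times(\R^{n-1}/r\Lambda).
\]
Its lift to $M_1=T^n$ has $j^{n-1}$ bubbles. We use the coordinate $z=(t,x)/r$, and the notation $\bar\varphi$, $\varphi^\perp$ for averages over the torus factor. The operator $P_g$ preserves this splitting. For small $r$ it is invertible on functions $\varphi=\varphi^\perp$, and
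\begin{equation}\label{perp}
\|\varphi\|_{C^3_z}\leq Cr^4\|P_g\varphi\|_\infty ,
\end{equation}
where derivatives are taken in $z$. Otherwise a rescaled limit would be a nonzero bounded biharmonic function on a flat cylinder with zero mean on every slice. Fourier series show that no such function exists.

\medskip\noindent\textbf{Step 1: the ansatz.}
Let $\mathcal X$ be the closed convex set of pairs $(\beta,m)$, with $\beta$ even, such that
\[
\|\bar\beta-u_0\|_{C^2}+|m-m_0|\leq\eta_1,\qquad\|\beta^\perp\|_{C^1_z}\leq C_1r^3,\qquad|\bar\beta(0)|\leq(C_1+1)r^3.
\]
The constant $\eta_1$ will be small and $C_1$ large. Below, $o(1)$ refers to $r\to0$ and is uniform on $\mathcal X$. Define $\lambda$ and $\nu$ by
\[
I\lambda^a=m|\Lambda|r^{a+3},\qquad\nu=(r\lambda)^ar^3.
\]
Then $\lambda$ is comparable to $r^{1+3/a}$, and $\nu$ is comparable to $\lambda^{2a}$.

In the coordinates $(t,x)$ we have $g=e^{\hat h}$, with $\hat h$ even and trace-free. Put $h(z)=\chi(z)\hat h(rz)$ and $b(y)=(r\lambda)^a\chi(\lambda y)\beta(r\lambda y)$. Let $(V,c)$ be given by Proposition \ref{LS}. Then $c_1=\dots=c_n=0$, and $V=(1+o(1))U$ uniformly.

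Let $\zeta(z)$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_{3/2}$. Set
\[
V_r=(r\lambda)^{-a}V(z/\lambda),\qquad u=\beta+\zeta V_r.
\]
Then $P_gu=u_+^p$ holds if $c_0=0$ and
\begin{equation}\label{beta}
P_g\beta=\beta_+^p+F,\qquad F=-[P_g,\zeta]V_r+u_+^p-\beta_+^p-\zeta\big((\beta+V_r)_+^p-\beta_+^p\big).
\end{equation}
The function $F$ is supported in $1\leq|z|\leq3/2$.

Write $G_0(z)=G_0(z,0)$. Since $U\sim IG_0$ at infinity, interior estimates give
\begin{equation}\label{Vr}
V_r=m|\Lambda|r^3\big(G_0(z)+o(1)\big)\quad\text{in }C^3_{\rm loc}(B_2\setminus0).
\end{equation}
Hence $F=m|\Lambda|r^{-1}(F_0(z)+o(1))$, where $F_0=\delta_0-\Delta^2(\zeta G_0)$ is smooth and $\int F_0=1$. In particular,
\begin{equation}\label{Fbar}
\|\bar F-m\delta_0\|_{W^{-1,1}}=o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: the multiplier.}
Condition \eqref{delta} holds with $\delta=\epsilon_Wr^2\lambda^d$. Take $d=2$ if $n\geq9$, and $d$ slightly less than $a$ otherwise. Then
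\begin{equation}\label{ten}
\delta^2\leq C\epsilon_W^2\nu,\qquad\text{because}\qquad(2a-2d)(1+3/a)\leq4.
\end{equation}
For $n=10$ the last inequality is an equality.

On $\mathcal X$ we have $|\beta|\leq C(r^3+t^2)$. So $|b|\leq C\nu(1+\lambda^2|y|^2/r)$, where $\lambda^2/r\to0$. Also $b-b(0)=o(\nu)$ locally uniformly, and $|b|\leq C\nu/r$. The integral in \eqref{tail} is therefore at most
\[
C(\nu/r)^{p+1}\lambda^{-n}\leq C\nu\,r^{4+(12-n)/a}=o(\nu).
\]
Lemma \ref{back} gives
\begin{equation}\label{c0}
\frac{r^3c_0}{aI\nu}=-\beta(0)+r^3\big(O(\epsilon_W^2)+o(1)\big).
\end{equation}

\medskip\noindent\textbf{Step 3: the fixed point.}
Define a map $(\beta,m)\mapsto(\beta_1,m_1)$ by
\begin{gather*}
P_g\beta_1^\perp=(\beta_+^p+F)^\perp,\qquad\bar\beta_1(0)=\bar\beta(0)+\frac{r^3c_0}{aI\nu},\\
(\bar P-pu_0^{p-1})\bar\beta_1-m_1\delta_0=\overline{\beta_+^p}-pu_0^{p-1}\bar\beta+\bar F-m\delta_0.
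\end{gather*}
It is well defined by \eqref{lin} and \eqref{perp}, and it is continuous and compact.

Since $(\beta_+^p)^\perp=O(C_1r^3)$, \eqref{perp} gives $\|\beta_1^\perp\|_{C^1_z}\leq(C+o(1))r^3$, with $C$ independent of $C_1$. By \eqref{c0}, $|\bar\beta_1(0)|\leq(C_1+1)r^3$ when $\epsilon_W$ and $r$ are small. By \eqref{u0}, \eqref{lin} and \eqref{Fbar},
\[
\|\bar\beta_1-u_0\|_{C^2}+|m_1-m_0|\leq C\|\bar\beta-u_0\|_\infty^2+o(1).
\]
So the map preserves $\mathcal X$ for suitable $C_1$ and $\eta_1$, and Schauder's theorem gives a fixed point.

At the fixed point $c_0=0$ and \eqref{beta} holds, so $P_gu=u_+^p$. The same estimates show that
\[
\bar\beta\to u_0\ \text{ in }C^2,\qquad m\to m_0,\qquad|\beta(0)|\leq(C\epsilon_W^2+o(1))r^3.
\]
Moreover $\beta^\perp/r^3\to m_0|\Lambda|Y$ locally uniformly in $z$, where $Y=Y^\perp$ is the bounded solution of $\Delta^2Y=F_0^\perp$.

\medskip\noindent\textbf{Step 4: positivity.}
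The function $\bar\beta$ is even and $C^2$-close to $u_0\geq t^2/C$. So $\bar\beta(t)\geq\bar\beta(0)+t^2/C$ for $|t|\leq1$, and
\[
u\geq\beta(0)+t^2/C+\beta^\perp-\beta^\perp(0)+\zeta V_r.
\]
This is positive for $|t|\geq C'r^{3/2}$, with $C'$ large. It is also positive in a small fixed ball about $z=0$, where $V_r\geq r^3(\lambda+|z|)^{-2a}/C$ dominates.

In the remaining region, $t/r\to0$ and $z$ stays away from $0$. There \eqref{Vr} gives
\[
u/r^3\geq m_0|\Lambda|\big(Y(z)-Y(0)+\zeta G_0(z)\big)-C\epsilon_W^2-o(1).
\]
Now $Y+(\zeta G_0)^\perp=\mathcal G$, so $Y+\zeta G_0-\mathcal G$ is constant on the slice $t=0$. On that slice the expression in parentheses therefore equals $\mathcal G-\mathcal G_*$. By Lemma \ref{lattice}, it has a positive lower bound that depends only on $\Lambda$. Hence $u>0$, provided that $\epsilon_W$ was chosen small enough and $r$ is small. By elliptic regularity $u$ is smooth.

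The bubble contributes at least a fixed positive amount to $\int_{M_r}u^{p+1}$. So the lift $u_j$ to $T^n$ satisfies $\int u_j^{p+1}dv_g\geq j^{n-1}/C$. A fixed constant multiple of $u_j^{2/a}g$ belongs to $\mathfrak M_g$, and its volume tends to infinity with $j$. \qed

\end{document}
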